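\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\FA}{{\mathbb A}}
\newcommand{\FP}{{\mathbb P}}
\newcommand{\FQ}{{\mathbb Q}}
\newcommand{\FR}{{\mathbb R}}
\newcommand{\FS}{{\mathbb S}}
\newcommand{\FT}{{\mathbb T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\add}{Add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Main Theorem 1}
\title{Large Cardinals with Very Few Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that over any model with a measurable cardinal $\kappa$, one can
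force $\kappa$ to carry exactly $\tau$ normal measures, for any cardinal
$\tau$ with $1\le\tau\le\kappa^+$, without changing the class of
measurable cardinals. Apter, Cummings and Hamkins proved this for
$\tau=\kappa^+$. Neither inner model theory nor the Ultrapower Axiom is
used. The method extends to higher cardinals. Relative to a supercompact
cardinal, it is consistent that there is a supercompact cardinal and the
Mitchell order is linear at every measurable cardinal, and a similar
result holds for rank-into-rank embeddings. Some open questions appear at
the end.
\end{abstract}

\section{Introduction and Preliminaries}

The number of normal measures on a measurable cardinal $\kappa$ is not
decided by ZFC. There is just one in Kunen's model $L[U]$ \cite{Ku}, and
there are $2^{2^\kappa}$ after the forcing of Kunen and Paris \cite{KP}.
Mitchell \cite{Mi} and Baldwin \cite{Ba} obtained intermediate values in
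inner models for stronger hypotheses. In \cite{ACH}, Apter, Cummings and
Hamkins showed that over any ground model the number can be forced to be
$\kappa^+$, with no change in the class of measurable cardinals. In
\cite{FM}, Friedman and Magidor realized every nonzero value
$\tau\le\kappa^{++}$ by forcing over $L[U]$. In \cite{Ka1}, Kaplan removed
the fine structure from their argument, giving a forcing after which each
normal measure of the ground model has exactly $\tau$ normal extensions.

For values below $\kappa^+$, these results require a model that already
has few measures, and this is an obstacle in the presence of very large
cardinals. Goldberg \cite{Go} proved that the Ultrapower Axiom makes the
Mitchell order linear, so that each measurable cardinal has a unique normal
measure of order $0$. However, that axiom is not known to be consistent
with a supercompact cardinal. Apter, Kaplan and Poveda \cite{AKP} have
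recently controlled the number of normal measures on several very large
measurable cardinals, such as the first one above a supercompact cardinal.
Their theorems take the uniqueness of the measure of order $0$ as a
hypothesis.

We give a forcing that destroys all the normal measures except those we
select. It yields the following strengthening of the Main Theorem of
\cite{ACH}.

\begin{maintheorem}\label{main}
Let $\kappa$ be measurable and let $\tau$ be a cardinal with
$1\le\tau\le\kappa^+$. Then there is a forcing extension, with the same
measurable cardinals as $V$, in which $\tau$ is still a cardinal and
$\kappa$ carries exactly $\tau$ normal measures. The same holds for every
cardinal $\tau>2^\kappa$ such that $(\kappa,\tau]$ contains no measurable
cardinal. Given $\gamma<\kappa$, the forcing can be taken to be
$\gamma$-directed closed.
\end{maintheorem}

\noindent In particular, any measurable cardinal can be forced to have a
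unique normal measure. If $2^\kappa=\kappa^+$, every nonzero cardinal below
the next measurable cardinal is a possible value.

The construction is also compatible with supercompactness.
Theorem~\ref{linear} shows that the Mitchell order on normal measures can
be forced to be linear while a supercompact cardinal, or a rank-into-rank
embedding, is preserved. Theorem~\ref{orderzero} shows that a supercompact
cardinal $\kappa$ can have any nonzero number $\tau\le\kappa^+$ of normal
measures of order $0$. Corollary~\ref{least} and Theorem~\ref{orderzero}
settle the small values left open in Questions 2 and 8 of \cite{ACH}. It
also follows that a $2^\kappa$-supercompact cardinal need not carry two
normal measures of order $0$. That question goes back to \cite{SRK}, and it
was answered in \cite{Go} conditionally on an iteration hypothesis.

Several ingredients are borrowed. Nonstationary supports, the fusion
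argument for them, and the plan of limiting lifts by making a generic
filter unique come from \cite{FM}; see also \cite{GK,Ka1,AKP}, and
\cite{Ka2} for unique lifts through full support products over discrete
sets. The use of Theorem~\ref{hamkins} in place of core model theory
follows \cite{ACH} and \cite{Ka1}. Destroying measurability by one forcing
and restoring it by a second, so that the two together have a dense closed
subset, is an idea of Kunen \cite{Ku2}. Our threads are a variant of the
threads through square sequences. The new step is to iterate the first of
the two forcings with full support and the second with nonstationary
support. Full support attaches a separate generic object to each normal
measure of the ground model, and we can then restore the measures
individually.

We fix some terminology. We write $q\le p$ when $q$ is stronger than $p$. A
partial order is \emph{$\gamma$-closed} (\emph{$\gamma$-directed closed})
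if every decreasing sequence (directed set) of fewer than $\gamma$
conditions has a lower bound. It is \emph{$\mu$-distributive} if any $\mu$
dense open sets have dense intersection. The forcing $\add(\gamma,\tau)$
adds $\tau$ Cohen subsets of $\gamma$. For a normal measure $W$ on $\mu$,
the ultrapower embedding is $j_W:V\to M_W$. The \emph{Mitchell order} on
the normal measures on $\mu$ is given by $U\lhd W$ iff $U\in M_W$. A
measure has \emph{order $0$} if it is $\lhd$-minimal, or equivalently, if
it concentrates on nonmeasurable cardinals.

We use the standard facts on lifting embeddings found in \cite{Cu}. An
embedding $j:V\to M$ lifts to $j:V[G]\to M[H]$ with $j(G)=H$ exactly when
$j''G\subseteq H$. Suppose that every element of $M$ has the form
$j(f)(\mu)$, where $\mu$ is the critical point and $\dom f=\mu$. Then the
same is true of any lift, which is therefore the ultrapower by its derived
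measure $\{X\subseteq\mu\mid\mu\in j(X)\}$. If in addition the forcing is
$\mu$-distributive, then $j''G$ generates an $M$-generic filter. None of
this requires $j$ to be definable in its domain. By L\'evy and Solovay
\cite{LS}, forcing of size less than $\mu$ does not affect the
measurability of $\mu$, and likewise for strong compactness and
supercompactness. Lastly, we need the following case of a theorem of
Hamkins.

\begin{theorem}[\cite{Ha}; see {\cite[Theorem 2]{ACH}}]\label{hamkins}
Let $G$ be generic for $\FQ*\dot\FR$, where $\FQ$ is nontrivial,
$|\FQ|\le\eta$, and $\dot\FR$ is forced to be $\eta^+$-closed. If $j$ is
the ultrapower embedding of $V[G]$ by a normal measure $\mathcal U$ on a
cardinal $\mu>\eta$, then $j\rest V$ is a definable class of $V$. In
particular, $\mathcal U\cap V$ belongs to $V$ and is a normal measure
there.
\end{theorem}

\section{Prescribing the Number of Measures on a Measurable Cardinal}

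We define a family of iterations and determine the normal measures in the
resulting extensions (Theorem~\ref{class}). The Main Theorem and the
results of Section~\ref{higher} then come from different choices of
parameters.

Let $\alpha$ be regular and uncountable. An \emph{$\alpha$-list} is a
sequence $B=\la B_\xi\mid\xi<\alpha^+\ra$ with $B_\xi\subseteq\xi$. Its
proper initial segments are \emph{partial $\alpha$-lists}. A set
$c\subseteq\alpha^+$ \emph{follows} a list or partial list $b$ if, for each
limit point $\xi$ of $c$ of cofinality $\alpha$, the set $b_\xi$ is defined
and equals $c\cap\xi$. A \emph{thread} of $B$ is a club in $\alpha^+$ that
follows $B$. A list has at most one thread, since two clubs in $\alpha^+$
have unboundedly many common limit points of cofinality $\alpha$.

Given $\alpha$-lists $B^y$ for $y\in Y$, the associated \emph{threading
forcing} consists of the functions $t$ such that $\dom t\subseteq Y$,
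$|\dom t|\le\alpha$, and each $t(y)$ is a nonempty closed bounded subset of
$\alpha^+$ following $B^y$. A condition is extended by enlarging its domain
and end-extending its values. A generic filter yields a club $c_y$
following $B^y$ for each $y$. These clubs determine the filter: it consists
of the $t$ for which each $t(y)$ is an initial segment of $c_y$.

Fix a regular cardinal $\delta$ and an ordinal $\theta>\delta$. Let $I$ be
the set of inaccessible cardinals in $(\delta,\theta)$, and assume that
\[ 2^\alpha=\alpha^+\quad\text{for all }\alpha\in I. \]
A \emph{selection iteration} $\la\FP_\beta\mid\beta\le\theta\ra$ forces
with $\add(\delta,1)$ at stage $\delta$ and with a poset $\FQ_\alpha$ at
each $\alpha\in I$. We write $G_\beta$ for the generic filter on
$\FP_\beta$.

Suppose that $\alpha\in I$ and $\FP_\alpha$ has been defined. We shall see
that in $V[G_\alpha]$, $\alpha$ is inaccessible and $2^\alpha=\alpha^+$. We
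shall also call certain normal measures $W\in V$ on $\alpha$
\emph{active}, and attach to each of them an $\alpha$-list
$B^W\in V[G_\alpha]$. All of this depends only on the stages below
$\alpha$. The \emph{parameters} at stage $\alpha$, which we are free to
choose in $V[G_\alpha]$, are:
\begin{itemize}
\item a poset $\FA_\alpha$, which is either the trivial poset
$\{\emptyset\}$ or the set of binary sequences of length less than
$\alpha^{++}$, ordered by extension;
\item an open set $O_\alpha(y)\subseteq\FA_\alpha$, possibly empty, for
each \emph{index} $y$. The indices are the active measures on $\alpha$ and
one extra symbol $\star$.
\end{itemize}
We say that $a$ \emph{accepts} $y$ if $a\in O_\alpha(y)$. In $V[G_\alpha]$,
let $\FQ_\alpha$ consist of the triples $(a,b,t)$, ordered coordinatewise,
such that:
\begin{itemize}
\item $a\in\FA_\alpha$;
\item $b$ is a partial $\alpha$-list, and $b=\emptyset$ unless $a$ accepts
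$\star$;
\item $t$ is a function on a set of at most $\alpha$ indices, all accepted
by $a$, whose values are nonempty closed bounded subsets of $\alpha^+$;
\item $t(W)$ follows $B^W$ and $t(\star)$ follows $b$, whenever these are
defined.
\end{itemize}
A condition is \emph{pure} if $t=\emptyset$, and $\FS_\alpha$ is the set of
pure conditions. A filter on $\FQ_\alpha$ or $\FS_\alpha$ \emph{accepts}
$y$ if the first coordinate of one of its members does. We record three
properties.
\begin{enumerate}
\item[(Q1)] Directed subsets of $\FQ_\alpha$ of size less than $\alpha$
have greatest lower bounds. One takes unions and closes each $t(y)$; a
point added in this way has cofinality less than $\alpha$. Decreasing
sequences in $\FS_\alpha$ of length at most $\alpha$ also have greatest
lower bounds, which are pure.
\item[(Q2)] $\FQ_\alpha$ is dense in $\FS_\alpha*\dot\FT_\alpha$. Here
$\FT_\alpha$ is the threading forcing for the lists $B^y$ with $y$ accepted
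by the generic filter, and $B^\star$ is the union of the second coordinates
in that filter. This holds because $\FS_\alpha$ is $\alpha^+$-closed.
\item[(Q3)] $\FQ_\alpha$ factors as $\FA_\alpha$ followed by an
$\alpha^{++}$-c.c.\ forcing. Indeed, two conditions in the quotient are
compatible if they have the same $b$ and their third coordinates agree on
their common domain. Since $2^\alpha=\alpha^+$, the $\Delta$-system lemma
applies.
\end{enumerate}

A condition in $\FP_\beta$ is a function $p$ on
$(\{\delta\}\cup I)\cap\beta$. We require that
$p(\delta)\in\add(\delta,1)$, that for $\alpha\in I\cap\beta$ the value
$p(\alpha)\in H(\alpha^{++})$ is a $\FP_\alpha$-name forced by every
condition to lie in $\dot\FQ_\alpha$, and that
\[ \supp(p)=\{\alpha\in I\cap\beta\mid
   \text{it is not forced by $\FP_\alpha$ that $p(\alpha)$ is pure}\} \]
is nonstationary in every inaccessible cardinal $\le\beta$. The order is
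the usual one for iterations. Thus no restriction is placed on the set of
coordinates where $p$ is pure but nontrivial.

For $\alpha\in I$ we have $\FP_\alpha\subseteq H(\alpha^+)$, and so
$|\FP_\alpha|\le\alpha^+$. Hence every name for an element of $\FQ_\alpha$
is forced to equal one in $H(\alpha^{++})$, and we make such replacements
tacitly.

For $\delta\le\nu<\beta$ and $p\in\FP_\beta$, let
$p^{>\nu}=p\rest(\nu,\beta)$. As usual, $\FP_\beta$ factors as
$\FP_{\nu+1}$ followed by the \emph{tail}
$\{p^{>\nu}\mid p\in\FP_\beta\}$, in which $u\le v$ iff
$r\cat u\le r\cat v$ for some $r\in G_{\nu+1}$. The next four lemmas, when
applied to $\FP_\mu$, use only the stages below $\mu$. They therefore
justify the recursive definition.

\begin{lemma}\label{tail}
Let $\nu^*$ be the least element of $I$ above $\nu$. Then
$|\FP_{\nu+1}|<\nu^*$. Every $\FP_{\nu+1}$-name for an element of the tail
is forced to be equivalent to one fixed element of the tail. The tail is
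forced to be $\nu^*$-directed closed.
\end{lemma}

\begin{proof}
The bound on the size is immediate. Given a name for an element of the
tail, take a maximal antichain deciding it, and mix the possible values
coordinate by coordinate. The support of the result is contained in a union
of fewer than $\nu^*$ supports, so it is nonstationary in every
inaccessible cardinal above $\nu$.

For closure, it now suffices to consider a sequence
$\la u_i\mid i<\rho\ra\in V$, with $\rho<\nu^*$, whose range is forced by
some condition to be directed. Let $u(\alpha)$ name the greatest lower
bound of $\{u_i(\alpha)\mid i<\rho\}$ if this set is directed, and the
trivial condition otherwise. Then $\supp(u)\subseteq\bigcup_i\supp(u_i)$,
and induction on the coordinates shows that $u$ is a lower bound.
\end{proof}

In particular, $\FP_\theta$ is $\delta$-directed closed, and
Theorem~\ref{hamkins} applies with $\eta=|\add(\delta,1)|$. Also, the
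stages above $\mu\in I$ change neither the normal measures on $\mu$ nor
their Mitchell order. The next lemma adapts the fusion argument of
\cite{FM}.

\begin{lemma}\label{fusion}
Let $\mu\in I$, let $p\in\FP_\mu$, and let $D_i\subseteq\FP_\mu$ be dense
open for $i<\mu$. There are a decreasing sequence $\la p_i\mid i<\mu\ra$
below $p$, a lower bound $q$ for it, and a continuous increasing sequence
$\la\nu_i\mid i<\mu\ra$ in $[\delta,\mu)$ such that:
\begin{enumerate}
\item[(a)] $q\rest(\nu_i+1)=p_i\rest(\nu_i+1)$, and this condition forces
that $r\cat p_i^{>\nu_i}\in D_i$ for some $r\in\dot G_{\nu_i+1}$;
\item[(b)] if $\alpha\in I\cap\mu$ and $\nu_\alpha=\alpha$, then
$\alpha\notin\supp(q)$, and $q\rest\alpha$ forces that $q(\alpha)$ is the
greatest lower bound of $\{p_i(\alpha)\mid i<\alpha\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along with $p_i$ we choose a club $C_i\subseteq\mu$ disjoint from
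$\supp(p_i)$. Let $\nu_0=\delta$. For $i>0$, let $\nu_i$ be the least
member of $\bigcap_{k<i}C_k$ above all the earlier $\nu_k$. This makes the
sequence continuous.

At step $i$ we first define $p_i^-$. Let $p_0^-=p$ and $p_{k+1}^-=p_k$. For
limit $i$, let $p_i^-$ agree with $p_k$ on $\nu_k+1$ for each $k<i$. At each
coordinate $\alpha\ge\nu_i$, let it name the greatest lower bound of the
$p_k(\alpha)$, as in Lemma~\ref{tail}. For $\alpha>\nu_i$ this is possible
because $i<\alpha$. For $\alpha=\nu_i$ it is possible because all the
$p_k(\alpha)$ are pure, and the bound is then pure. The support of $p_i^-$
misses the club $\{\nu_k\mid k<i\}$ of $\nu_i$, and above $\nu_i$ it is
contained in $\bigcup_{k<i}\supp(p_k)$. So $p_i^-$ is a condition.

By density, $p_i^-\rest(\nu_i+1)$ forces that some tail $u$ below that of
$p_i^-$ satisfies $r\cat u\in D_i$ for some $r\in\dot G_{\nu_i+1}$.
Lemma~\ref{tail} provides a single $u$ forced to have this property. Put
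$p_i=(p_i^-\rest(\nu_i+1))\cat u$.

Finally let $q=\bigcup_i p_i\rest(\nu_i+1)$. Its support misses the club
$\{\nu_i\mid i<\mu\}$, so it is a condition, and (a) and (b) hold by
construction.
\end{proof}

Since $D_\alpha$ is open, (a) has the following consequence for the club of
$\alpha$ with $\nu_\alpha=\alpha$:
\begin{equation}\label{reduce}
q\rest(\alpha+1)\Vdash
\exists r\in\dot G_{\alpha+1}\ (r\cat q^{>\alpha}\in D_\alpha).
\end{equation}

A \emph{$\mu$-model} is an $N\prec H(\chi)$, for a large regular $\chi$,
which has size $\mu$, is closed under sequences of length less than $\mu$,
and contains $\mu$ and the iteration defined so far. For such an $N$, we
have $V_\mu\subseteq N$, and $N\cap\mu^+$ is an ordinal of cofinality
$\mu$. Suppose that $p\in N$ and that the $D_i$ enumerate the dense open
subsets of $\FP_\mu$ in $N$. By the closure of $N$, each step of the
preceding construction can be performed in $N$, so that every $p_i$ lies in
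$N$. We then call $q$ an \emph{$N$-fusion} below $p$. By (a), a generic
filter $G$ containing $q$ meets every $D_i\cap N$. As in the theory of
proper forcing, it follows that $N[G]\prec H(\chi)[G]$ and $N[G]\cap V=N$.

From here through Theorem~\ref{class}, fix $\mu\in I$ and write $G=G_\mu$.

\begin{lemma}\label{preserve}
In $V[G]$, $\mu$ is inaccessible, $\mu^+$ and $\mu^{++}$ are preserved, and
$2^\mu=\mu^+$. Every set of $\mu$ ordinals in $V[G]$ is covered by a set of
size $\mu$ in $V$. For each normal measure $W\in V$ on $\mu$, the model
$M_W[G]$ is closed under $\mu$-sequences in $V[G]$.
\end{lemma}

\begin{proof}
For each $\nu\in[\delta,\mu)$, Lemma~\ref{tail} factors $\FP_\mu$ as a
forcing of size less than $\mu$ followed by a $\nu^+$-closed one. So $\mu$
stays inaccessible. If $\dot f\in N$ names a function from $\mu$ to the
ordinals, then an $N$-fusion forces $\dot f$ to equal the name
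\[ \{(\check z,r)\mid z\in N,\ r\in N\cap\FP_\mu,\
   r\Vdash\check z\in\dot f\}. \]
This name has size $\mu$, which gives the covering assertion. It belongs to
$M_W$, which gives closure. It belongs to $H(\mu^+)$ when $\dot f$ is
$2$-valued, which gives $2^\mu=\mu^+$. Finally, $\mu^{++}$ is preserved
because $|\FP_\mu|\le\mu^+$.
\end{proof}

Let $W\in V$ be a normal measure on $\mu$. In $M_W$, the poset
$j_W(\FP_\mu)$ is a selection iteration beginning with $\FP_\mu$. Write its
stage $\mu$, as computed in $M_W[G]$, in the form $\FS^W*\dot\FT^W$ given
by (Q2). Supports are nonstationary in $\mu$, so $j_W(p)(\mu)$ names a pure
condition for every $p\in\FP_\mu$. Let
\[ g^W=\text{the filter on $\FS^W$ generated by }
   \{j_W(p)(\mu)^G\mid p\in G\}. \]
Note that $g^W\in V[G]$.

\begin{lemma}\label{lift}
The filter $g^W$ is $M_W[G]$-generic. If $h\subseteq\FT^W$ is
$M_W[G][g^W]$-generic, then exactly one $M_W$-generic filter
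$H\subseteq j_W(\FP_\mu)$ contains $j_W''G$ and begins with $G*g^W*h$.
\end{lemma}

\begin{proof}
A dense open subset of $\FS^W$ in $M_W[G]$ has a name of the form
$j_W(\alpha\mapsto\dot E_\alpha)(\mu)$, where each $\dot E_\alpha$ is a
$\FP_\alpha$-name for a dense open subset of $\FS_\alpha$. Given $p$,
replace $p(\alpha)$ by a name for an extension in $\dot E_\alpha$, at every
$\alpha\in(I\cap\mu)\setminus\supp(p)$ simultaneously. The support is
unchanged, so the result is a condition $q\le p$, and $j_W(q)(\mu)$ names
an element of the given dense set. Thus $g^W$ is generic.

The filter $H_0=G*g^W*h$ contains $j_W(p)\rest(\mu+1)$ for all $p\in G$. So
the conditions $r\cat j_W(p)^{>\mu}$, for $r\in H_0$ and $p\in G$, generate
a filter $H\supseteq j_W''G$. Any filter as in the statement contains $H$,
so it remains to see that $H$ is generic. Let
$D=j_W(\alpha\mapsto D_\alpha)(\mu)$, where each $D_\alpha$ is dense open.
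By density, some $q\in G$ satisfies \eqref{reduce} on a club. Applying
$j_W$, we find $r\in H_0$ with $r\cat j_W(q)^{>\mu}\in D$.
\end{proof}

We can now complete the definition of the iteration. The measure $W$ is
\emph{active} if $g^W$ accepts $\star$. In that case, $B^W$ is the union of
the second coordinates of the conditions in $g^W$. It is a $\mu$-list by
genericity.

If $U\in M_W$ is a normal measure on $\mu$, then $M_W[G]$ and $V[G]$ agree
about $g^U$, about whether $U$ is active, and about $B^U$. The reason is
that $M_W$ and $V$ have the same functions from $\mu$ to $V_\mu$. Let
$Z(W)$ consist of the measures $U\in M_W$ accepted by $g^W$, together with
$W$ itself if $W$ is active. After renaming $\star$ as $W$, the poset
$\FT^W$ is the threading forcing for $\la B^U\mid U\in Z(W)\ra$. By
Lemma~\ref{preserve}, it is the same whether computed in $M_W[G][g^W]$ or
in $V[G]$.

Let $K\subseteq\FQ_\mu$ be $V[G]$-generic, and let $Z$ be the set of
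measures accepted by $K$. The following lemma is the main point of the
construction.

\begin{lemma}\label{seal}
The poset $\FQ_\mu$ is $\mu$-distributive in $V[G]$. For an active measure
$W$ on $\mu$, the list $B^W$ has a thread in $V[G][K]$ if and only if
$W\in Z$.
\end{lemma}

\begin{proof}
Work in $V$. Let $(p,\dot x)\in\FP_\mu*\dot\FQ_\mu$, let $N$ be any
$\mu$-model containing this condition and $\dot\FQ_\mu$, and put
$\xi=N\cap\mu^+$. Let $q\le p$ be an $N$-fusion, obtained from
$\la p_i\mid i<\mu\ra$.

Enumerate as $\la\dot E_i\mid i<\mu\ra$ the names in $N$ for dense open
subsets of $\FQ_\mu$. Using (Q1) and the closure of $N$, choose names
$\dot x_i=(\dot a_i,\dot b_i,\dot t_i)$ in $N$ which are forced to form a
decreasing sequence below $\dot x$ with $\dot x_i\in\dot E_i$. We read
$t_i(y)$ as $\emptyset$ when it is undefined. For each normal measure
$W\in N$ on $\mu$, let
\[ \sigma_W=\{(\check\eta,r)\mid\eta<\xi,\ r\in N\cap\FP_\mu,\
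   \exists i<\mu\ (r\Vdash\check\eta\in\dot t_i(\check W))\}. \]
This name belongs to $H(\mu^+)$, and hence to $M_W$. If $q\in G$, then each
$t_i(W)$ is a bounded subset of $\mu^+$ lying in $N[G]$, so it is contained
in $\xi$. Also, $G\cap N$ decides each statement
$\check\eta\in\dot t_i(\check W)$ with $\eta<\xi$. Therefore
$\sigma_W^G=\bigcup_i t_i(W)$.

\smallskip
\emph{Step 1. There is $q'\le q$ forcing that}
\begin{equation}\label{guess}
B^W_\xi=\bigcup_{i<\mu}t_i(W)\quad\text{for every active $W\in N$ on $\mu$.}
\end{equation}
Let $W\in N$ be a normal measure on $\mu$, and suppose that $q\in G$.
Applying $j_W$ to Lemma~\ref{fusion}(b), we see that $j_W(q)(\mu)^G$ is the
greatest lower bound of the conditions $j_W(p_i)(\mu)^G$ for $i<\mu$. Each
of these lies in $N[G]$, so its second coordinate has length less than
$\xi$. Thus the second coordinate of $j_W(q)(\mu)^G$ has length at most
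$\xi$.

In $M_W$, take a name $\dot s_W$ for a pure extension of
$j_W(q)(\mu)=(a,b,\emptyset)$ obtained as follows. First extend $a$ to an
$a'$ which either accepts $\star$ or has no extension accepting $\star$.
Then, if $a'$ accepts $\star$ and $b$ has length at most $\xi$, extend $b$
to a partial list whose $\xi$th entry is $\sigma_W^G$. Write
$\dot s_W=j_W(f_W)(\mu)$. Choose $X_W\in W$, contained in
$I\setminus\supp(q)$, such that $f_W(\alpha)$ names a pure extension of
$q(\alpha)$ for all $\alpha\in X_W$.

We may take the sets $X_W$ to be pairwise disjoint. To see this, enumerate
the normal measures on $\mu$ in $N$ without repetition as
$\la W_i\mid i<\rho\ra$, where $\rho\le\mu$. For $i\ne k$, choose disjoint
sets $Y_{ik}\in W_i$ and $Y_{ki}\in W_k$. By normality, $W_i$ contains
\[ \{\alpha\in(i,\mu)\mid\alpha\in Y_{ik}
   \text{ for all $k<\min(\alpha,\rho)$ with $k\ne i$}\}, \]
and these sets are pairwise disjoint.

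Let $q'(\alpha)=f_W(\alpha)$ for $\alpha\in X_W$, and let $q'$ agree with
$q$ elsewhere. Then $q'\le q$ is a condition with the same support, and
$j_W(q')(\mu)=\dot s_W$ for each of our measures $W$. If $q'\in G$ and $W$
is active, then the first coordinate of $\dot s_W^G\in g^W$ has an
extension accepting $\star$, and so it accepts $\star$ itself. Hence
$B^W_\xi=\sigma_W^G$, which is \eqref{guess}.

\smallskip
\emph{Step 2. If $q'\in G$, then $\la x_i\mid i<\mu\ra$ has a lower bound
$x^*$ in $\FQ_\mu$.}
Let $Y=\bigcup_i\dom t_i$. Each $\dom t_i$ belongs to $N[G]$ and has size
at most $\mu$, so every measure in $Y$ lies in $N[G]\cap V=N$. For
$y\in Y$, put $c_y=\bigcup_i t_i(y)\subseteq\xi$. A value $t(y)$ can always
be extended by adding one arbitrarily large point, and the $x_i$ meet every
dense open set in $N[G]$. Therefore $c_y$ is club in $\xi$.

Let $a^*=\bigcup_i a_i$, and let $t^*(y)=c_y\cup\{\xi\}$ for $y\in Y$. The
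partial list $\bigcup_i b_i$ has length at most $\xi$. If $\star\notin Y$,
let $b^*$ be this partial list. Otherwise, extend it to a $b^*$ with
$b^*_\xi=c_\star$. By \eqref{guess}, each $t^*(W)$ follows $B^W$. So
$x^*=(a^*,b^*,t^*)$ is a condition, and it extends every $x_i$.

\smallskip
\emph{Step 3. Conclusion.}
Suppose that $p$ forces some $\mu$-sequence of dense open sets to have no
common element below $\dot x$. Choose $N$ to contain a name for the
sequence, and let $q'\in G$. Then $x^*$ belongs to all the sets, a
contradiction. This proves distributivity. It follows that $K$ adds a
thread to $B^W$ for every $W\in Z$.

Now suppose that $(p,\dot x)$ forces that $W$ is active, that $W\notin Z$,
and that $\dot d$ is a thread of $B^W$. Choose $N$ to contain $W$ and
$\dot d$, and take generic filters with $q'\in G$ and $x^*\in K$. For each
$\eta<\xi$, some $x_i$ decides the least element of $d$ above $\eta$, and
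the value lies in $N[G]\cap\mu^+=\xi$. So $\xi$ is a limit point of $d$ of
cofinality $\mu$, and $B^W_\xi=d\cap\xi$ is nonempty. But $W\notin Z$
implies that $W\notin\dom t_i$ for all $i$, so $B^W_\xi=\emptyset$ by
\eqref{guess}. This is a contradiction.
\end{proof}

\begin{lemma}\label{restrict}
Let $j$ be the ultrapower embedding of $V[G][K]$ by a normal measure
$\mathcal U$ on $\mu$. Then $W=\mathcal U\cap V$ belongs to $V$, and
$j\rest V=j_W$.
\end{lemma}

\begin{proof}
Theorem~\ref{hamkins} gives $W\in V$. Write $j\rest V:V\to M$. The class
$X=\{j(f)(\mu)\mid f\in V,\ \dom f=\mu\}$ is an elementary substructure of
$M$, canonically isomorphic to $M_W$. It suffices to show that $X$ contains
every ordinal, for then $X=M$. We have $\mu^+\subseteq X$: if $R\in V$
wellorders a subset of $\mu$ in type $\eta$, and $f(\alpha)$ is the type of
$R\rest\alpha$, then $j(f)(\mu)=\eta$.

Every ordinal has the form $j(f)(\mu)$ for some $f:\mu\to\mathrm{Ord}$, and
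$f\in V[G]$ by Lemma~\ref{seal}. Fix a name $\dot f$. Below any given
condition, apply Lemma~\ref{fusion} with $D_\alpha$ the set of conditions
deciding $\dot f(\alpha)$. Let $q$ be the result, and let
$C=\{\alpha\mid\nu_\alpha=\alpha\}$. By \eqref{reduce}, for each
$\alpha\in C\cap I$ there is a $\FP_{\alpha+1}$-name $\dot\zeta_\alpha$ for
an ordinal such that $q\Vdash\dot f(\alpha)=\dot\zeta_\alpha$.

By (Q3) and the $\alpha^{++}$-closure of $\FA_\alpha$, in $V[G_\alpha]$
there are densely many $a\in\FA_\alpha$ for which $(a,\emptyset,\emptyset)$
forces $\dot\zeta_\alpha$ into some fixed set of size at most $\alpha^+$.
Extend the first coordinate of $q(\alpha)$ to a name for such an $a$, at
all $\alpha\in C\cap I$ simultaneously, to obtain $q'\le q$. Since
$|\FP_\alpha|\le\alpha^+$, there is in $V$ a sequence of functions
$e_\alpha:\alpha^+\to\mathrm{Ord}$ such that $q'$ forces
$\dot f(\alpha)\in\operatorname{ran}(e_\alpha)$ for all
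$\alpha\in C\cap I$.

By density, we may assume that $q'\in G$. As $C\cap I\in W$, we get
$j(f)(\mu)=j(\alpha\mapsto e_\alpha)(\mu)(\eta)$ for some $\eta<\mu^+$.
This ordinal belongs to $X$.
\end{proof}

\begin{theorem}\label{class}
Every normal measure on $\mu$ in $V[G][K]$ extends a normal measure of $V$.
A normal measure $W\in V$ on $\mu$ extends to a normal measure in $V[G][K]$
if and only if $Z(W)\subseteq Z$, and the extension $W^*$ is then unique.
\end{theorem}

\begin{proof}
Suppose that $Z(W)\subseteq Z$. The pure forcing $\FS_\mu$ adds no
$\mu$-sequences, so $\FT^W$ is the factor of $\FT_\mu$ obtained by
restricting conditions to $Z(W)$. Thus $K$ induces a filter
$h\subseteq\FT^W$ which is generic over $V[G]$, and hence over its submodel
$M_W[G][g^W]$. By Lemma~\ref{lift}, we can lift $j_W$ in $V[G][K]$ to an
embedding $V[G]\to M_W[H]$. Since $\FQ_\mu$ is $\mu$-distributive, the
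image of $K$ generates a generic filter, and the embedding lifts to
$V[G][K]$. Its derived measure is a normal measure in $V[G][K]$ extending
$W$.

Conversely, let $\mathcal U$ be a normal measure on $\mu$ in $V[G][K]$,
with embedding $j$. By Lemma~\ref{restrict}, $j$ is a lift of $j_W$, where
$W=\mathcal U\cap V$. The filter $j(G)$ contains $j_W''G$, so it begins
with $G*g^W*h$ for some generic $h\subseteq\FT^W$. This $h$ gives a thread
of $B^U$ in $V[G][K]$ for each $U\in Z(W)$. By Lemma~\ref{seal},
$Z(W)\subseteq Z$.

Threads are unique, so $W$ determines $h$. By Lemma~\ref{lift}, it then
determines $j(G)$, and hence $j\rest V[G]$. Every subset of $\mu$ in
$V[G][K]$ lies in $V[G]$, so $W$ determines $\mathcal U$.
\end{proof}

We are ready for the Main Theorem, which we restate.

\begin{mainagain}
Let $\kappa$ be measurable and let $\tau$ be a cardinal with
$1\le\tau\le\kappa^+$. Then there is a forcing extension, with the same
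measurable cardinals as $V$, in which $\tau$ is still a cardinal and
$\kappa$ carries exactly $\tau$ normal measures. The same holds for every
cardinal $\tau>2^\kappa$ such that $(\kappa,\tau]$ contains no measurable
cardinal. Given $\gamma<\kappa$, the forcing can be taken to be
$\gamma$-directed closed.
\end{mainagain}

\begin{proof}
Let $\delta<\kappa$ be the successor of a singular strong limit cardinal,
with $\delta>\gamma$, and with $\delta>\tau$ if $\tau<\kappa$. We force
twice. Each forcing consists of $\add(\delta,1)$ followed by a forcing that
is directed closed up to the next inaccessible cardinal. Such a forcing
does not affect measurability below $\delta$, since $2^\mu<\delta$ for all
inaccessible $\mu<\delta$. There are no inaccessible cardinals in
$[\delta,2^{<\delta}]$, so by Theorem~\ref{hamkins} it creates no
measurable cardinals at all. Both forcings will be smaller than any
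measurable cardinal above $\kappa$, so those cardinals are preserved.

The first forcing is a standard preparation, like the one in \cite{ACH}.
Let $\FR$ be the Easton support iteration which uses $\add(\delta,1)$
first, then $\add(\alpha^+,1)$ at each inaccessible
$\alpha\in(\delta,\kappa)$, and finally $\add(\kappa^+,\tau)$. It preserves
inaccessible cardinals, $\kappa^+$, and all cardinals above $2^\kappa$. In
particular, it preserves $\tau$. In the extension $V_1$, we have
$2^\alpha=\alpha^+$ for all inaccessible $\alpha\in(\delta,\kappa]$.

We recall why each $\mu\in(\delta,\kappa]$ that is measurable in $V$ has
$2^{\mu^+}$ normal measures of order $0$ in $V_1$. Take $U\in V$ of order
$0$ on $\mu$. Let $F$ be the generic filter below $\mu$, let $g$ be the one
at $\mu$, and let $g_0$ be the first Cohen set added by $g$. In $V[F][g]$,
the part of $j_U(\FR_\mu)$ above $\mu$ is atomless and $\mu^+$-closed. It
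has at most $\mu^+$ dense subsets in $M_U[F][g_0]$, because $j_U(2^\mu)$
has size $2^\mu$ in $V$ and hence size $\mu^+$ now. A binary tree of
conditions of height $\mu^+$ therefore produces $2^{\mu^+}$ distinct
$M_U[F][g_0]$-generic filters. Each gives a lift of $j_U$ to $V[F]$, and
then, by distributivity, to $V[F][g]$. Distinct lifts have distinct derived
measures. These remain normal measures in $V_1$, and they concentrate on
nonmeasurable cardinals because they extend $U$. In particular, $\kappa$
has at least $\tau$ normal measures of order $0$ in $V_1$.

Work over $V_1$. Choose a set $Z_\kappa$ of exactly $\tau$ normal measures
of order $0$ on $\kappa$. For each measurable $\mu\in(\delta,\kappa)$, let
$Z_\mu$ consist of one normal measure of order $0$ on $\mu$. The second
forcing is the selection iteration of length $\kappa+1$ in which every
$\FA_\mu$ is trivial, $\star$ is always accepted, and the accepted measures
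on $\mu$ are the members of $Z_\mu$. Because $\star$ is always accepted,
every normal measure is active, so these parameters are legitimate.

For the same reason, $W\in Z(W)$ for every $W$. If $W$ has order $0$, then
$Z(W)=\{W\}$. By Theorem~\ref{class}, the normal measures on $\mu$ in the
final model are exactly the $W^*$ for $W\in Z_\mu$. So the measurable
cardinals in $(\delta,\kappa)$ survive, and the normal measures on $\kappa$
are in bijection with $Z_\kappa$.

It remains to see that the second forcing preserves $\tau$. If
$\tau<\kappa$, this follows from $\delta$-closure. If $\tau$ is $\kappa$ or
$\kappa^+$, it follows from Lemmas~\ref{preserve} and~\ref{seal}. For
larger $\tau$, note that $\FP_{\kappa+1}$ is $\kappa^{++}$-c.c., by (Q3)
and the bound $|\FP_\kappa|\le\kappa^+$.
\end{proof}

Under the GCH no preparation is needed, and we can say exactly which
measures survive.

\begin{corollary}
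Assume the GCH, and let $Z$ be a nonempty set of normal measures of order
$0$ on $\kappa$. There is a forcing extension with the same measurable
cardinals in which each member of $Z$ has a unique normal extension, there
are no other normal measures on $\kappa$, and every measurable cardinal
below $\kappa$ has exactly one normal measure.
\end{corollary}

\begin{proof}
Use only the second forcing above, with $\delta=\omega$ and $Z_\kappa=Z$.
\end{proof}

The first part of the next corollary answers Question 2 of \cite{ACH}. The
second part was proved in \cite{AKP} assuming the GCH and that $\kappa$
has a unique normal measure to begin with.

\begin{corollary}\label{least}
Let $\lambda$ be supercompact, and let $\kappa$ be either
\begin{enumerate}
\item[(a)] the least measurable cardinal, or
\item[(b)] the least measurable cardinal above $\lambda$, if there is one.
\end{enumerate}
For each cardinal $\tau$ with $1\le\tau\le\kappa^+$, there is a forcing
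extension in which $\lambda$ and $\kappa$ keep these properties and
$\kappa$ has exactly $\tau$ normal measures. Part (a) also holds with
``strongly compact'' in place of ``supercompact''.
\end{corollary}

\begin{proof}
In case (a), the forcing of the Main Theorem has size less than $\lambda$.
In case (b), first use Laver's preparation \cite{La} to make the
supercompactness of $\lambda$ indestructible by $\lambda$-directed closed
forcing, starting the preparation above $\tau$ if $\tau<\lambda$. It has
size $\lambda$, so $\kappa$ is still the next measurable cardinal. Then
apply the Main Theorem with $\gamma=\lambda$.
\end{proof}

\section{Ordering and Counting the Measures on Higher Cardinals}
\label{higher}

A supercompact cardinal $\kappa$ always has $2^{2^\kappa}$ normal measures.
The natural analogue of having a unique normal measure is to have just one
of each Mitchell rank, that is, for the Mitchell order to be linear. We
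obtain this by using the posets $\FA_\alpha$, which have so far been
trivial.

\begin{theorem}\label{linear}
Assume the GCH.
\begin{enumerate}
\item[(a)] Suppose that $\kappa$ is supercompact and no cardinal above
$\kappa$ is inaccessible. Then there is a forcing extension in which
$\kappa$ is supercompact and the Mitchell order is linear at every
measurable cardinal.
\item[(b)] Suppose that $j:V_\lambda\to V_\lambda$ is a nontrivial
elementary embedding, where $\lambda$ is the supremum of the critical
sequence. Then there is a forcing extension $V[G]$ in which $j$ extends to
an elementary embedding of $(V_\lambda)^{V[G]}$ into itself and the
Mitchell order is linear at every measurable cardinal below $\lambda$.
\end{enumerate}
Both extensions preserve cofinalities and the GCH.
\end{theorem}

\noindent The GCH can be forced while preserving a supercompact cardinal
\cite{Me} or a rank-into-rank embedding \cite{Co,Di}, and the universe can
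be cut at the first inaccessible cardinal above $\kappa$. So the side
hypotheses add no consistency strength. In (b), the model
$(V_\lambda)^{V[G]}$ satisfies ZFC, the GCH and the linearity of the
Mitchell order, and it has a proper class of supercompact limits of
supercompact cardinals. Thus the uniqueness hypothesis of \cite{AKP} is
consistent with the GCH and the large cardinals used there, relative to a
rank-into-rank embedding.

Assume the GCH. In a selection iteration where no $\FA_\alpha$ is trivial,
let $A^W$ be the union of the first coordinates of the conditions in $g^W$,
for $W$ a normal measure on $\mu\in I$. This is a binary sequence of length
$(\mu^{++})^{M_W}$, whose proper initial segments lie in $M_W[G_\mu]$.
Since $2^\mu=\mu^+$, its length is less than $\mu^{++}$. So $A^W$ is itself
a condition in $\FA_\mu$.

The \emph{linearizing iteration} is the selection iteration with
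$\delta=\omega$, with every $\FA_\mu$ nontrivial, and with
\begin{align*}
O_\mu(W)&=\{a\in\FA_\mu\mid A^W\subseteq a\},\\
O_\mu(\star)&=\{a\in\FA_\mu\mid
 \text{there is no active $W$ on $\mu$ with $a\subseteq A^W$}\}.
\end{align*}
These sets are open, and the recursion is definable without parameters. The
next four lemmas concern this iteration.

\begin{lemma}\label{decode}
Let $U,W\in V$ be normal measures on $\mu\in I$, and let $G=G_\mu$.
\begin{enumerate}
\item[(a)] If $A^U=A^W$, then $U=W$.
\item[(b)] If $A^U\in M_W[G]$, then $U\in M_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\FP_\mu$. Since $|\FP_\alpha|\le\alpha^+$, there is a function
$f\in V$ such that, for each $\alpha\in I\cap\mu$, the ordinal
$f(\alpha)<\alpha^{++}$ is forced to bound the length of the first
coordinate of $p(\alpha)$. Given such an $f$ and a set $X\subseteq\mu$ in
$V$, define $p_X\le p$ as follows. At each $\alpha$, pad the first
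coordinate with zeros to length $f(\alpha)$, and then append $1$ if
$\alpha\in X$ and $0$ if not. For every normal measure $U'$ on $\mu$,
\begin{equation}\label{bit}
p_X\Vdash\dot A^{U'}\bigl(j_{U'}(f)(\mu)\bigr)=
\begin{cases}1&\text{if }X\in U',\\0&\text{if }X\notin U'.\end{cases}
\end{equation}

(a) Suppose that $p\Vdash\dot A^U=\dot A^W$ and $X\in U\setminus W$.
Comparing lengths gives $(\mu^{++})^{M_U}=(\mu^{++})^{M_W}$. By increasing
$f$ separately on $X$ and on its complement, we may arrange that
$j_U(f)(\mu)=j_W(f)(\mu)$. Then $p_X\Vdash\dot A^U\ne\dot A^W$ by
\eqref{bit}, a contradiction.

(b) Take a name $\sigma\in M_W$ and a condition $p$ forcing over $V$ that
$\dot A^U=\sigma$. Let $f$ be as above, and let $\eta=j_U(f)(\mu)$. By
\eqref{bit},
\[ U=\{X\subseteq\mu\mid p_X\Vdash\sigma(\check\eta)=1\}. \]
The model $M_W$ contains $\FP_\mu$, $\sigma$, $\eta$ and the map
$X\mapsto p_X$, and forcing for atomic formulas is absolute. So $U\in M_W$.
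\end{proof}

\begin{lemma}\label{chain}
After the linearizing iteration, the Mitchell order is linear at every
$\mu\in I$.
\end{lemma}

\begin{proof}
Use the notation $G$, $K$, $Z$ of Theorem~\ref{class}, and let $A$ be the
union of the first coordinates in $K$. Thus $Z$ is the set of active $U$
with $A^U\subseteq A$. We first show that for every normal measure $W\in V$
on $\mu$,
\begin{equation}\label{criterion}
W\text{ extends to a normal measure in }V[G][K]\iff A^W\subseteq A.
\end{equation}
Every $U\in Z(W)$ is active and satisfies $A^U\subseteq A^W$. So if
$A^W\subseteq A$, then $Z(W)\subseteq Z$, and $W$ extends.

Conversely, suppose that $Z(W)\subseteq Z$. If $W$ is active, then
$W\in Z$, and so $A^W\subseteq A$. Suppose that $W$ is not active, and
consider stage $\mu$ of $j_W(\FP_\mu)$ in $M_W[G]$. By genericity, some
proper initial segment $a_0$ of $A^W$ has no extension accepting $\star$.
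So every extension of $a_0$ extends further to a condition of the form
$A^U$, with $U\in M_W$ active. By genericity again, $A^W$ is a union of
conditions of this form. The measures $U$ involved belong to
$Z(W)\subseteq Z$, and therefore $A^W\subseteq A$. This proves
\eqref{criterion}.

Now let $U^*\ne W^*$ be normal measures on $\mu$ in $V[G][K]$, extending
$U$ and $W$. By Theorem~\ref{class}, $U\ne W$. By \eqref{criterion} and
Lemma~\ref{decode}(a), $A^U$ and $A^W$ are distinct initial segments of
$A$. Say that $A^U$ is the shorter. Then $A^U\in M_W[G]$, and so $U\in M_W$
by Lemma~\ref{decode}(b).

The ultrapower of $V[G][K]$ by $W^*$ contains the model
$M'=M_W[G][g^W][h]$ from the proof of Theorem~\ref{class}. This is an
extension of $M_W$ by its own linearizing iteration through stage $\mu$, in
which $A^W$ plays the role of $A$. By \eqref{criterion} applied over $M_W$,
the measure $U$ extends to a normal measure $U'$ of $M'$. Since
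$M_W[G]\subseteq M'\subseteq V[G][K]$, the models $M'$ and $V[G][K]$ have
the same subsets of $\mu$. So $U'$ is a normal measure in $V[G][K]$, and
$U'=U^*$ by uniqueness. Hence $U^*\lhd W^*$.
\end{proof}

\begin{lemma}\label{gch}
If $\theta$ is not inaccessible, then the linearizing iteration
$\FP_\theta$ preserves cofinalities and the GCH.
\end{lemma}

\begin{proof}
Let $\eta$ be regular. We check that cofinalities greater than $\eta$ stay
greater than $\eta$, and that $2^\eta=\eta^+$ in the extension. By
Lemma~\ref{tail}, it is enough to consider $\FP_{\eta+1}$, which we read as
$\FP_\theta$ if $\eta\ge\theta$. If $\eta\in I$, apply
Lemmas~\ref{preserve} and~\ref{seal}. If $\eta=\alpha^+$ with
$\alpha\in I$, then by (Q3) the forcing consists of a poset of size at most
$\eta$, an $\eta^+$-closed poset, and an $\eta^+$-c.c.\ poset of size at
most $\eta^+$. Each of these preserves both properties. In every other case
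$|\FP_{\eta+1}|\le\eta$, and both properties are clear.

A singular cardinal $\rho$ thus remains a strong limit, so
$2^\rho=\rho^\eta$, where $\eta$ is its cofinality. All new
$\eta$-sequences are added by $\FP_{\eta+1}$, which has size less than
$\rho$. Hence $2^\rho=\rho^+$.
\end{proof}

We turn to the preservation of large cardinals. Here full support creates a
difficulty, since an embedding $j$ with critical point $\kappa$ imposes all
the conditions $j(p)(\kappa)$ on stage $\kappa$. The definition of
$O_\kappa(\star)$ was chosen so that these conditions have a lower bound.

\begin{lemma}\label{master}
Let $j:V\to M$ be an elementary embedding with critical point $\kappa\in I$
and $H(\kappa^{++})\subseteq M\subseteq V$. Let $W\in V$ be its derived
normal measure. Let $m_W\in\FP_{\kappa+1}$ be trivial below $\kappa$ and
name $(A^W,\emptyset,\emptyset)$ at $\kappa$. Then $j(\FP_{\kappa+1})$
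begins with $\FP_{\kappa+1}$, and $m_W$ forces that
\begin{equation}\label{start}
j(p)\rest(\kappa+1)\in G_{\kappa+1}\quad\text{for all }p\in G_{\kappa+1}.
\end{equation}
The same holds for an embedding $j:V_\lambda\to V_\lambda$ as in
Theorem~\ref{linear}(b).
\end{lemma}

\begin{proof}
Let $G=G_\kappa$. The model $M$ contains every normal measure on $\kappa$,
and $M[G]$ contains $H(\kappa^{++})^{V[G]}$. So $M[G]$ computes the
parameters at $\kappa$ and the poset $\FQ_\kappa$ correctly. This gives the
first assertion.

Let $k:M_W\to M$ be the factor map, $k(j_W(f)(\kappa))=j(f)(\kappa)$. It
fixes $\FP_\kappa$, each element of $\FP_\kappa$, and each ordinal
$\le\kappa^+$. It therefore lifts to $k:M_W[G]\to M[G]$. The lift fixes
each subset of $\kappa^+$ in its domain, and hence each binary sequence in
$M_W[G]$ of length less than $(\kappa^{++})^{M_W}$.

We claim that $W$ is not active. Otherwise, some $a\subseteq A^W$ accepts
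$\star$ in $M_W[G]$. By elementarity, $a=k(a)\in O_\kappa(\star)$. But $W$
is active and $a\subseteq A^W$, contrary to the definition of
$O_\kappa(\star)$.

It follows that for each $p\in G$, the condition $j_W(p)(\kappa)^G$ has the
form $(a,\emptyset,\emptyset)$ with $a\subseteq A^W$. Applying $k$, we get
$j(p)(\kappa)^G=(a,\emptyset,\emptyset)$, which is extended by
$(A^W,\emptyset,\emptyset)$. Also $j(p)\rest\kappa=p$. For
$p\in\FP_{\kappa+1}$, the restriction $j(p)\rest(\kappa+1)$ depends only on
$p\rest\kappa$, so \eqref{start} follows. For $j:V_\lambda\to V_\lambda$,
argue in the same way with the ultrapower of $V_\lambda$ in place of $M_W$.
\end{proof}

The rest of the lifting is Silver's master condition argument. We state it
for an arbitrary selection iteration, so that it can be used twice.

\begin{lemma}\label{silver}
Let $\FP=\FP_{\kappa+1}$ be a selection iteration, where $\kappa$ is the
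largest inaccessible cardinal, and let $G_{\kappa+1}$ be generic. Suppose
that for arbitrarily large $\lambda$, there is in $V$ a
$\lambda$-supercompactness embedding $j:V\to M$ with critical point
$\kappa$ such that $j(\FP)$ begins with $\FP$ and \eqref{start} holds. Then
$\kappa$ is supercompact in $V[G_{\kappa+1}]$.
\end{lemma}

\begin{proof}
Write $V'=V[G_{\kappa+1}]$, and fix $\rho\ge\kappa$. Take such a $j$ with
$\lambda\ge|\FP|$ and $\lambda\ge(2^{\rho^{<\kappa}})^{V'}$. Then
$M[G_{\kappa+1}]$ is closed under $\lambda$-sequences in $V'$. There are no
inaccessible cardinals of $M$ in $(\kappa,\lambda]$. So by
Lemma~\ref{tail}, the tail of $j(\FP)$ above $\kappa$ is
$\lambda^+$-directed closed in $M[G_{\kappa+1}]$, and hence in $V'$.

By \eqref{start}, the set $\{j(p)^{>\kappa}\mid p\in G_{\kappa+1}\}$ is
directed, so it has a lower bound. Force over $V'$ with the tail below this
bound, and lift $j$ to $V'$. The normal fine measure on
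$P_\kappa(\rho)^{V'}$ derived from $j''\rho$ belongs to $V'$, because the
tail is $\lambda^+$-closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
(a) There is only a set of normal measures on $\kappa$. So some $W$ is
derived from $\lambda$-supercompactness embeddings for arbitrarily large
$\lambda$. Force with the linearizing iteration $\FP_{\kappa+1}$ below
$m_W$. By Lemmas~\ref{master} and~\ref{silver}, $\kappa$ remains
supercompact. Every measurable cardinal of the extension lies in $I$, so
Lemmas~\ref{chain} and~\ref{gch} give the remaining conclusions.

(b) Let $\la\kappa_n\mid n<\omega\ra$ be the critical sequence, and let
$\FP_\lambda$ be the linearizing iteration. Write $\FP^n$ and $G^n$ for
$\FP_{\kappa_n+1}$ and $G_{\kappa_n+1}$. By definability,
$j(\FP^n)=\FP^{n+1}$. As in the usual lifting arguments for such embeddings
\cite{Co,Di}, we build a master condition one interval at a time. We choose
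$m_n\in\FP^n$, each an initial segment of the next, such that
\[ m_n\Vdash\forall p\in\dot G^n\ \bigl(j(p)\rest(\kappa_n+1)\in\dot G^n\bigr). \]
Lemma~\ref{master} supplies $m_0$. The condition $m_n$ forces that
$\{j(p)^{>\kappa_n}\mid p\in G^n\}$ is a directed subset of the tail of
$\FP^{n+1}$, of size at most $|\FP^n|$. By Lemma~\ref{tail}, there is a
tail $u$ which $m_n$ forces to be a lower bound. Let $m_{n+1}=m_n\cat u$.
Then $m_{n+1}$ forces $j''G^n\subseteq G^{n+1}$. This continues the
induction, since
$j(p)\rest(\kappa_{n+1}+1)=j(p\rest(\kappa_n+1))$ for $p\in\FP^{n+1}$.

As $\lambda$ is singular, $\bigcup_n m_n$ is a condition. Let $G$ be a
generic filter containing it. Then $j$ lifts to embeddings
$V_\lambda[G^n]\to V_\lambda[G^{n+1}]$ which extend one another. Call their
union $j^*$. Put $R_n=(V_{\kappa_n})^{V[G]}$, which belongs to
$V_\lambda[G^n]$ by Lemma~\ref{tail}. We have $j^*(R_n)=R_{n+1}$, so
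$j^*\rest R_n:R_n\to R_{n+1}$ is elementary. For $n=0$ this map is the
identity, and so $R_0\prec R_1$. Applying $j^*$ repeatedly gives
$R_n\prec R_{n+1}$ for all $n$. The union of this elementary chain is
$(V_\lambda)^{V[G]}$, so $j^*$ is an elementary embedding of that model
into itself. Lemmas~\ref{chain} and~\ref{gch} finish the proof.
\end{proof}

In the model of Theorem~\ref{linear}(a), the supercompact cardinal has
exactly one normal measure of order $0$. A third choice of parameters gives
the other small values asked about in Question 8 of \cite{ACH}.

\begin{theorem}\label{orderzero}
Suppose that $\kappa$ is supercompact, no cardinal above $\kappa$ is
inaccessible, and $\tau$ is a cardinal with $1\le\tau\le\kappa^+$. Then
there is a forcing extension preserving $\tau$ in which $\kappa$ is
supercompact and has exactly $\tau$ normal measures of order $0$.
\end{theorem}

\begin{proof}
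Choose $\delta$ and force with $\FR$ as in the proof of the Main Theorem,
using $\add(\kappa^+,1)$ at the last stage. This preserves the
supercompactness of $\kappa$, by the argument of Lemma~\ref{silver}.
Indeed, for a sufficiently closed $j$, the iteration $j(\FR)$ begins with
$\FR$, its tail is highly directed closed, and \eqref{start} holds because
the supports are Easton. Take the extension as the new ground model. Fix a
set $Z_\kappa$ of exactly $\tau$ normal measures of order $0$ on $\kappa$.
By \cite{La}, there is $\ell:\kappa\to V_\kappa$ such that for all large
$\lambda$, some $\lambda$-supercompactness embedding $j$ satisfies
$j(\ell)(\kappa)=Z_\kappa$.

For measurable $\mu\in(\delta,\kappa)$, let $Z_\mu=\ell(\mu)$ if this is a
nonempty set of normal measures of order $0$ on $\mu$. Otherwise, let
$Z_\mu$ be the set of all such measures. Force with the selection iteration
$\FP_{\kappa+1}$ in which every $\FA_\mu$ is trivial, $\star$ is accepted
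exactly when $\mu$ is not measurable in the ground model, and the accepted
measures on $\mu$ are the members of $Z_\mu$. The active measures are then
precisely those of order $0$, and $Z(W)=\{W\}$ for each of them.

By Theorem~\ref{class}, a measure of order $0$ on $\mu$ extends if and only
if it belongs to $Z_\mu$. As in the Main Theorem, $\tau$ is preserved and
the measurable cardinals are unchanged. So a normal measure $W^*$ on
$\kappa$ has order $0$ exactly when $W$ does, and there are $\tau$ such
measures.

Finally, let $\lambda$ be large and let $j:V\to M$ be a
$\lambda$-supercompactness embedding with $j(\ell)(\kappa)=Z_\kappa$. Then
$\kappa$ is measurable in $M$, and $j(\FP_{\kappa+1})$ begins with
$\FP_{\kappa+1}$. The only pure condition at stage $\kappa$ is the trivial
one, so \eqref{start} holds. By Lemma~\ref{silver}, $\kappa$ remains
supercompact.
\end{proof}

We end with some questions that these arguments leave open.

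\begin{enumerate}
\item If $\kappa$ is $\lambda$-supercompact for a regular $\lambda>\kappa$,
can one force $P_\kappa(\lambda)$ to carry exactly one normal fine measure?
The value $\lambda^+$ is obtained in \cite{ACH}. Our analysis covers only
normal measures on $\kappa$.

\item If $\kappa$ is measurable and $2^\kappa>\kappa^+$, can one always
force $\kappa$ to have a unique normal measure while keeping
$2^\kappa>\kappa^+$? All our models satisfy $2^\kappa=\kappa^+$.

\item Can the Mitchell order be made linear everywhere while all the
supercompact cardinals of an arbitrary ground model are preserved?
Theorem~\ref{linear}(a) assumes that there is no inaccessible cardinal
above $\kappa$.

\item Can the Ultrapower Axiom itself be forced in the presence of a
supercompact cardinal? Theorem~\ref{linear} gives one of its consequences,
but we have not controlled the countably complete ultrafilters that are not
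normal.
\end{enumerate}

\end{document}
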